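\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\Cdb}{\mathbb{C}}
\newcommand{\Rdb}{\mathbb{R}}
\newcommand{\Zdb}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Positive analytic contractions on non-commutative $L^p$]
{Dilation and maximal regularity of positive analytic contractions on
non-commutative $L^p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $M$ be a von Neumann algebra with a normal semi-finite faithful trace and
let $1<p<\infty$. We prove that Weis's theorem holds on $L^p(M)$: every bounded
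analytic semigroup of positive contractions has maximal regularity, and its
negative generator has a bounded $H^\infty$ calculus of angle less than $\pi/2$.
We deduce a substitute for Akcoglu's dilation theorem. If a positive contraction
$T$ on $L^p(M)$ is a Ritt operator, then $T^n=QU^nJ$ for all $n\geq 0$, where
$J,Q$ are bounded and $U$ is induced by a trace preserving $*$-automorphism. The
operators are given on a single $L^p$-space, and they need be neither completely
positive nor symmetric.
\end{abstract}

\maketitle

\section{Introduction}
By the theorem of Akcoglu and Sucheston \cite{AS}, a positive contraction on a
classical $L^p$-space, $1<p<\infty$, is the compression of an invertible
isometry of a larger $L^p$-space. Its strongest consequences concern analytic
operators. Weis \cite{W1} showed that every bounded analytic semigroup of
positive contractions on $L^p$ has maximal regularity. By the work of Kalton and
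Weis \cite{KW}, its negative generator then has a bounded $H^\infty$ calculus of
angle less than $\pi/2$. Le Merdy and Xu \cite{LMX} obtained the discrete
counterpart, together with square function and maximal inequalities for the
powers of the operator. In all these results the hypotheses involve only one
value of $p$.

Now let $L^p(M)$ be the non-commutative $L^p$-space of a tracial von Neumann
algebra. Junge and Le Merdy \cite{JL} proved that the dilation theorem fails
there, even for completely positive contractions. This prompted the study of
special classes, in particular of absolutely dilatable maps, which are
compressions of trace preserving $*$-automorphisms. Duquet and Le Merdy
\cite{DL} showed that a Schur multiplier is of this kind exactly when its symbol
has the form $\tau(d(s)^*d(t))$ for a unitary valued function $d$. This is a
rigid algebraic condition, and Haagerup and Musat \cite{HM} had seen it fail
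for a positive unital Schur multiplier on $4\times4$ matrices. The question
behind these works is how much of the classical theory survives for operators
that are merely positive contractions on $L^p(M)$.

Most of the available answers need an extra structure. A bounded $H^\infty$
calculus is known when a dilation exists \cite{JLX}. This covers the symmetric
quantum Markov semigroups, by a theorem of Junge, Ricard and Shlyakhtenko
\cite{JRS}; see also \cite{HRW} for dilations of convex combinations of Lamperti
operators. For operators acting contractively on all the spaces $L^q(M)$, one
can interpolate with $L^2(M)$. This gives the $R$-sectoriality of positive
diffusion semigroups \cite[Chapter 5]{JLX} and maximal inequalities for powers
\cite{JX,Bek,LMX,PR}. On a single space $L^p(M)$, Akcoglu's maximal ergodic
theorem was established very recently \cite{Erg}, and growth estimates for
positive semigroups are studied in \cite{CLR}. To our knowledge, neither maximal
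regularity nor a dilation theorem was known in this generality. We prove both
for analytic operators.

We begin with the discrete case. An operator $T$ is a \emph{Ritt operator} if
the sequences $(T^n)_{n\geq0}$ and $(n(T^n-T^{n-1}))_{n\geq1}$ are bounded. A
\emph{Stolz domain} is the interior of the convex hull of $1$ and a disc
$\{\vert z\vert<r\}$ with $0<r<1$. Let $\Omega_0=\{-1,1\}^{\Zdb}$ carry its Haar
measure, and let $U$ be the shift of $\Omega_0$, acting on
$$
L^p(\Omega_0;L^p(M))=L^p\bigl(L^\infty(\Omega_0)\overline{\otimes}M\bigr).
$$
Thus $U$ is induced by a trace preserving $*$-automorphism.

\begin{theorem}\label{1Ritt}
Let $1<p<\infty$ and let $T\colon L^p(M)\to L^p(M)$ be a positive contraction.
The following assertions are equivalent.
\begin{itemize}
\item [(i)] $T$ is a Ritt operator.
\item [(ii)] There are a Stolz domain $\mathcal B$ and a constant $K$ such that
$\norm{\varphi(T)}\leq K\sup_{\mathcal B}\vert\varphi\vert$ for every polynomial
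$\varphi$.
\end{itemize}
In this case $T$ is $R$-Ritt, and there exist bounded operators
$J\colon L^p(M)\to L^p(\Omega_0;L^p(M))$ and
$Q\colon L^p(\Omega_0;L^p(M))\to L^p(M)$ such that
\begin{equation}\label{1Dil}
T^n=QU^nJ,\qquad n\geq0.
\end{equation}
\end{theorem}

A factorization such as (\ref{1Dil}) is called a loose dilation \cite{AL}. It
cannot be upgraded to an absolute dilation, see Remark \ref{6HM}.

Theorem \ref{1Ritt} will follow from our main result, which concerns
semigroups. If $-A$ generates a $C_0$-semigroup of contractions, we set
$$
\Lambda(A)=\sup_{\re\lambda>0}\norm{\lambda(\lambda+A)^{-1}}.
$$
The semigroup is bounded analytic if and only if $\Lambda(A)<\infty$.

\begin{theorem}\label{1Main}
Let $1<p<\infty$ and let $(T_t)_{t\geq0}$ be a bounded analytic semigroup of
positive contractions on $L^p(M)$, with generator $-A$. Then $A$ has a bounded
$H^\infty(\Sigma_\theta)$ calculus for
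$$
\theta=\frac{\pi}{2}-\frac{c_p}{\Lambda(A)},
$$
where $c_p>0$ depends only on $p$. The bound of the calculus depends only on $p$
and $\Lambda(A)$. In particular, $A$ has maximal regularity.
\end{theorem}

No condition is imposed on the action of $T_t$ on $M$ or on any other $L^q(M)$.
Weis's proof interpolates between the spaces $L^p(\ell^q)$, and the classical
$H^\infty$ calculus comes from the dilation theorem. Neither step carries over.
The Rademacher averages of $L^p(M)$ are not described by the spaces
$L^p(M;\ell^q)$, and no dilation is available at the outset.

We use instead a family of Hilbertian norms, one for each scale, built from the
resolvent applied to a positive element $f$. There are two main points. First,
an operator that is dominated by a positive one and is small on $L^p(M)$ is also
small for these norms (Proposition \ref{3Gain}). This transfers analyticity to
each of the Hilbert spaces. Second, if $g$ is self-adjoint, the function
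$\norm{\,\cdotp}_p^p$ is as smooth at $f+ig$ as it is at $f$ (Lemma
\ref{3Upper}). This allows us to estimate $g=m(A)f$ by an elementary telescoping
inequality.

Several ingredients adapt known ideas. The use of convexity for square functions
with $p<2$ goes back to Stein \cite{St}; see \cite{HN} for telescoping arguments
with semigroups. Lemma \ref{3Upper} rests on a version of Kato's inequality for
fractional powers of accretive operators \cite{K2}. The endpoint estimate in
Proposition \ref{3Gain} is a dual form of the Schwarz inequality of Kadison and
Choi \cite{Choi}. The interpolation by triangular projections follows Junge and
Parcet \cite{JP} and Ricard and Xu \cite{RX}. The passage from functional
calculus to dilations is taken from \cite{FW,AL,AFL}.

Section \ref{SBack} contains the background. The weighted norms are studied in
Section \ref{SWeights}, and the estimates on resolvents are in Section
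\ref{SPrep}. Theorem \ref{1Main} is proved in Section \ref{SProof}. Section
\ref{SRitt} contains the proof of Theorem \ref{1Ritt}, a dilation theorem for
commuting operators and a maximal inequality for powers. In Section \ref{SDom}
we treat operators that are only dominated by positive contractions.

\section{Functional calculus and dilations}\label{SBack}
Throughout, $M$ is a von Neumann algebra with a normal semi-finite faithful
trace $\tau$. We write $L^p=L^p(M)$, and we identify the dual of $L^p$ with
$L^{p'}$ through $\tau(xy)$. We refer to \cite{PX} for these spaces. They are
UMD spaces when $1<p<\infty$. For operators $S,S'$ on $L^p$, the notation
$S\leq S'$ means that $S'-S$ is positive. We write $a\lesssim b$ if $a\leq Cb$
with $C$ depending only on $p$, and $a\lesssim_\Lambda b$ if $C$ may also depend
on a parameter $\Lambda$.

For $0<\theta<\pi$, let
$\Sigma_\theta=\{\lambda\neq0:\vert\arg\lambda\vert<\theta\}$. Let
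$H_0^\infty(\Sigma_\theta)$ be the space of holomorphic functions on
$\Sigma_\theta$ that are
$O(\min(\vert\lambda\vert,\vert\lambda\vert^{-1})^s)$ for some $s>0$. If $A$ is
sectorial of angle less than $\theta$ and $m\in H_0^\infty(\Sigma_\theta)$, then
$m(A)$ is defined by a Cauchy integral. We say that $A$ has a bounded
$H^\infty(\Sigma_\theta)$ calculus if $\norm{m(A)}\leq K\norm{m}_\infty$ for all
such $m$. The square root $B=A^{1/2}$ is sectorial of half the angle, and
$m(A)=\widetilde m(B)$ with $\widetilde m(\lambda)=m(\lambda^2)$. See \cite{Haa}
for these facts.

If $-A$ generates a bounded analytic semigroup $(T_t)$ on $X$, \emph{maximal
regularity} means that $u\mapsto\int_0^tAT_{t-s}u(s)\,ds$ is bounded on
$L^q(\Rdb_+;X)$ for $1<q<\infty$. An operator $T$ is \emph{$R$-Ritt} if the two
sequences in the definition of a Ritt operator are $R$-bounded. If $T$ is a Ritt
contraction, then $(e^{-t(I-T)})_{t\geq0}$ is a bounded analytic semigroup of
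contractions, see \cite{LM}. It is positive when $T$ is.

Let $(\varepsilon_k)_{k\in\Zdb}$ be the coordinate functions on $\Omega_0$. We
normalize the shift by $U\varepsilon_k=\varepsilon_{k-1}$. The following results
are known.

\begin{theorem}\label{2Known}
Let $X=L^p(M)$ with $1<p<\infty$, and let $\theta<\pi/2$.
\begin{itemize}
\item [(1)] If $A$ has a bounded $H^\infty(\Sigma_\theta)$ calculus on $X$, then
$A$ has maximal regularity \cite{KW,W2}. Moreover $e^{-tA}=QU_tJ$ for $t\geq0$,
where $(U_t)$ is a $C_0$-group of isometries of some space $L^p(\Omega;X)$ and
$J,Q$ are bounded \cite{FW,AFL}.
\item [(2)] Let $T$ be a Ritt operator on $X$ such that $I-T$ has a bounded
$H^\infty(\Sigma_\theta)$ calculus. Then $T$ is $R$-Ritt and satisfies the
assertion (ii) of Theorem \ref{1Ritt}. Moreover the series
$$
\sum_{k\geq0}\varepsilon_k\otimes T^k(I-T)^{1/2}x
$$
converges for every $x\in X$ and defines a bounded operator from $X$ into
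$L^p(\Omega_0;X)$ \cite{LM,AFL}.
\end{itemize}
\end{theorem}

\section{Hilbertian norms associated with a positive element}\label{SWeights}
In this section and the next one we assume that $1<p<2$, and we set
$$
\beta=1-\frac p2\in\Bigl(0,\frac12\Bigr).
$$
Let $h\in L^p_+$. For $\varphi\in L^{p'}$, the products $h^\beta\varphi$ and
$\varphi h^\beta$ belong to $L^2$. For $x\in L^p$ we define
\begin{equation}\label{3Def}
\norm{x}_h=\sup\bigl\{\vert\tau(x\varphi)\vert\ :\ \varphi\in L^{p'},\
\norm{h^\beta\varphi}_2^2+\norm{\varphi h^\beta}_2^2\leq1\bigr\}\in[0,\infty].
\end{equation}
In the commutative case, $\norm{x}_h^2$ is a multiple of
$\int\vert x\vert^2h^{p-2}$. If $s$ is the support of $h$, we let $H_h$ be the
space of all $x\in sL^ps$ with $\norm{x}_h<\infty$.

The function $\norm{\,\cdotp}_h$ is lower semi-continuous on $L^p$. Hence it
obeys the triangle inequality for series and Bochner integrals converging in
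$L^p$. If $\norm{x}_h<\infty$, the Riesz representation theorem in
$L^2\oplus L^2$ gives $\xi,\eta\in L^2$ such that
\begin{equation}\label{3Rep}
x=\xi h^\beta+h^\beta\eta,\qquad
\norm{\xi}_2^2+\norm{\eta}_2^2\leq\norm{x}_h^2.
\end{equation}
Since $\lambda\mapsto\lambda^{2\beta}$ is operator monotone, we also have
\begin{equation}\label{3Mono}
h\leq ck\quad\Longrightarrow\quad\norm{x}_k\leq c^\beta\norm{x}_h.
\end{equation}

The next two lemmas compare these norms with the convexity of
$\norm{\,\cdotp}_p^p$.

\begin{lemma}\label{3Lower}
Let $h,x\in L^p$ be self-adjoint, with $-h\leq x\leq h$. Then
$$
\frac{p-1}{2}\norm{x}_h^2\leq\norm{h+x}_p^p+\norm{h-x}_p^p-2\norm{h}_p^p.
$$
\end{lemma}

\begin{proof}
We claim that for $a,b\in L^p_+$ and $\varphi\in L^{p'}$,
\begin{equation}\label{3CS}
(p-1)\bigl\vert\tau((a-b)\varphi)\bigr\vert^2\leq
\tau\bigl((a-b)(a^{p-1}-b^{p-1})\bigr)
\bigl(\norm{\varphi a^\beta}_2^2+\norm{b^\beta\varphi}_2^2\bigr).
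\end{equation}
By approximation, we may assume that $a=\sum_i\lambda_ie_i$ and
$b=\sum_j\mu_jf_j$ are finite spectral decompositions, with
$\sum e_i=\sum f_j=1$. Then
$$
\tau((a-b)\varphi)=\sum_{i,j}(\lambda_i-\mu_j)\,\tau(e_if_j\cdot f_j\varphi e_i).
$$
For $\lambda,\mu\geq0$ we have
$(p-1)(\lambda-\mu)^2\leq(\lambda-\mu)(\lambda^{p-1}-\mu^{p-1})
(\lambda^{2\beta}+\mu^{2\beta})$. So (\ref{3CS}) follows from the
Cauchy--Schwarz inequality and the identities
\begin{align*}
\sum_{i,j}(\lambda_i-\mu_j)(\lambda_i^{p-1}-\mu_j^{p-1})\norm{e_if_j}_2^2
&=\tau\bigl((a-b)(a^{p-1}-b^{p-1})\bigr),\\
\sum_{i,j}(\lambda_i^{2\beta}+\mu_j^{2\beta})\norm{f_j\varphi e_i}_2^2
&=\norm{\varphi a^\beta}_2^2+\norm{b^\beta\varphi}_2^2.
\end{align*}

For $0<t\leq1$, take $a=h+tx$ and $b=h-tx$, and let
$\psi(t)=\norm{a}_p^p+\norm{b}_p^p$. Since $a,b\leq2h$, the inequality
(\ref{3CS}) gives
$$
\psi'(t)=p\,\tau\bigl(x(a^{p-1}-b^{p-1})\bigr)
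\geq p(p-1)2^{1-2\beta}\,t\norm{x}_h^2\geq(p-1)\,t\norm{x}_h^2.
$$
It remains to integrate over $[0,1]$.
\end{proof}

For $z\in L^p$ with polar decomposition $z=u\vert z\vert$, and $w\in L^p$, set
$$
\ell_z(w)=p\re\tau(\vert z\vert^{p-1}u^*w),\qquad
\Delta_z(w)=\norm{z+w}_p^p-\norm{z}_p^p-\ell_z(w).
$$
The functional $\ell_z$ is the derivative of $\norm{\,\cdotp}_p^p$ at $z$. Hence
$\Delta_z$ is convex and non-negative, and it vanishes at $0$. Also
$\Delta_z(w)=\Delta_{z^*}(w^*)$.

\begin{lemma}\label{3Upper}
Let $z=h+ig$, where $h\in L^p_+$ and $g\in L^p$ is self-adjoint. Then
$$
\Delta_z(w)\lesssim\norm{w}_h^2,\qquad w\in L^p.
$$
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{3Kato}
h^{2\beta}\lesssim\vert z\vert^{2\beta}.
\end{equation}
Let $\varepsilon,s>0$. In the algebra of measurable operators, set
$y=z+\varepsilon$, $v=y+s$ and $k=h+\varepsilon+s$. We have $v^*v\geq s^2$ and
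$vv^*\geq s^2$, so $v$ has a bounded inverse. Since
$vk^{-1}v^*=k+gk^{-1}g\geq k$, we get
$$
s(v^*v)^{-1}\leq v^{-1}k(v^{-1})^*\leq k^{-1}.
$$
Moreover $v^*v\leq2(y^*y+s^2)$. Therefore
$$
(y^*y+s^2)^{-1}\leq2s^{-1}(h+\varepsilon+s)^{-1}.
$$
Multiply by $s^{1-2\beta}$ and integrate over $s>0$. The integrals converge
because $0<2\beta<1$, and we obtain
$\vert y\vert^{-2\beta}\lesssim(h+\varepsilon)^{-2\beta}$. Taking inverses,
$$
h^{2\beta}\lesssim\vert y\vert^{2\beta}\leq(2\vert z\vert^2+2\varepsilon^2)^\beta
\leq2^\beta(\vert z\vert^{2\beta}+\varepsilon^{2\beta}).
$$
Letting $\varepsilon\to0$ proves (\ref{3Kato}).

Consequently $h^\beta=c\vert z\vert^\beta$ for some $c\in M$ with
$\norm{c}\lesssim1$. Let $\xi\in L^2$ and put $\xi'=\xi c$. Then
$z+\xi h^\beta=(u\vert z\vert^{p/2}+\xi')\vert z\vert^\beta$. The inequalities of
H\"older and Young give
$$
\norm{z+\xi h^\beta}_p^p
\leq\frac p2\bigl\Vert u\vert z\vert^{p/2}+\xi'\bigr\Vert_2^2+\beta\norm{z}_p^p
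=\norm{z}_p^p+\ell_z(\xi h^\beta)+\frac p2\norm{\xi'}_2^2.
$$
Thus $\Delta_z(\xi h^\beta)\lesssim\norm{\xi}_2^2$. Applying this to $z^*=h-ig$
yields $\Delta_z(h^\beta\eta)\lesssim\norm{\eta}_2^2$. The lemma follows from
(\ref{3Rep}) and the convexity of $\Delta_z$.
\end{proof}

We now come to the estimate that will carry analyticity over to the spaces
$H_h$.

\begin{proposition}\label{3Gain}
Let $h\in L^p_+$ and $K>0$. Let $V=\sum_{j=1}^8c_jV_j$, where
$\vert c_j\vert\leq1$ and the $V_j$ are positive operators on $L^p$ such that
$\norm{V_j}\leq K$ and $V_jh\leq Kh$. Then $V$ maps $H_h$ into itself, and
$$
\norm{Vx}_h\lesssim\norm{V}^{p-1}K^{2-p}\norm{x}_h,\qquad x\in H_h.
$$
\end{proposition}

\begin{proof}
Let $s$ be the support of $h$. The positive elements dominated by a multiple of
$h$ span a dense subspace of $sL^ps$, so each $V_j$ preserves $sL^ps$. Replacing
$M$ by $sMs$, we may assume that $s=1$. Let $e_n$ be the spectral projection of
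$h$ for the interval $(2^{n-1},2^n]$. Replacing $K$ by $2K$ and using
(\ref{3Mono}), we may also assume that
$$
h=\sum_{n\in\Zdb}2^ne_n.
$$
The projections $q_N=\sum_{\vert n\vert\leq N}e_n$ have finite trace and increase
to $1$. Hence $\F=\bigcup_Nq_NMq_N$ is dense in $L^r$ for every $r<\infty$.

\smallskip
\emph{Step 1: an endpoint estimate.} Let $r=2p$. We claim that for
$\xi,\eta,\varphi\in\F$,
\begin{equation}\label{3End}
\bigl\vert\tau\bigl(\varphi V(\xi h^{1/2}+h^{1/2}\eta)\bigr)\bigr\vert
\lesssim K\bigl(\norm{\xi}_r+\norm{\eta}_r\bigr)
\bigl(\norm{h^{1/2}\varphi}_{r'}+\norm{\varphi h^{1/2}}_{r'}\bigr).
\end{equation}
It suffices to treat a single $V_j$. Taking real and imaginary parts, we may
suppose that $\eta=\xi^*$ and $\varphi=\varphi^*\in q_NMq_N$. We normalize so
that $\norm{\xi}_r=\norm{h^{1/2}\varphi}_{r'}=1$. Set
$y=V_j(\xi h^{1/2}+h^{1/2}\xi^*)$ and $a=V_j(\xi\xi^*)$, so that
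$\norm{a}_p\leq K$. For real $t$, apply $V_j$ to the positive element
$(\xi-th^{1/2})(\xi-th^{1/2})^*$. This gives
\begin{equation}\label{3Quad}
ty\leq a+Kt^2h,\qquad t\in\Rdb.
\end{equation}
Let $k$ be a positive invertible element of $q_NMq_N$. Let $E$ be the spectral
measure of $k^{-1/2}\varphi k^{-1/2}$ in that algebra, and let
$\mu(\cdot)=k^{1/2}E(\cdot)k^{1/2}$. This is a positive operator valued measure,
and its moments of order $0,1,2$ are $k$, $\varphi$ and $\varphi k^{-1}\varphi$.
Integrating (\ref{3Quad}) against $\mu$ and taking the trace, we find
$$
\tau(\varphi y)\leq\tau(ak)+K\tau(bk^{-1}),\qquad\hbox{where } b=\varphi h\varphi.
$$
Note that $\tau(b^{r'/2})=1$. Choose $k=(b+\varepsilon q_N)^\gamma$ with
$\gamma=(p-1)/(2p-1)$, so that $\gamma p'=1-\gamma=r'/2$. Then
$\tau(bk^{-1})\leq1$, and $\norm{k}_{p'}\to1$ as $\varepsilon\to0$. Hence
$\tau(\varphi y)\leq2K$. The same holds for $-\varphi$, which proves
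(\ref{3End}).

\smallskip
\emph{Step 2: interpolation.} By (\ref{3Rep}), density and lower
semi-continuity, it is enough to bound $\tau(\varphi Vx)$ when
$x=\xi h^\beta+h^\beta\eta$, where $\xi,\eta,\varphi\in q_NMq_N$ and each of
$\xi$, $\eta$, $h^\beta\varphi$, $\varphi h^\beta$ has $L^2$-norm at most $1$.

Let $\T y=\sum_{i\leq j}e_iye_j$ be the triangular projection. For
$1<q<\infty$, it is bounded on $L^q$ with a constant depending only on $q$, see
\cite[Section 8]{PX}. It is contractive on $L^2$. We estimate
$\tau(\T(\varphi)Vx)$. The estimate for $\varphi-\T\varphi$ is the same, with
left and right exchanged.

Set $b=\T(\varphi h^\beta)$. For $\zeta$ in the strip $0\leq\re\zeta\leq1$, use
the polar decomposition $\xi=v\vert\xi\vert$ to define
$$
\xi(\zeta)=v\vert\xi\vert^{2(1-\zeta)/p+2\zeta/r}.
$$
Define $\eta(\zeta)$ in the same way, and $b(\zeta)$ with $(p',r')$ in place of
$(p,r)$. Then let
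$$
x(\zeta)=\xi(\zeta)h^{\zeta/2}+h^{\zeta/2}\eta(\zeta),\qquad
\varphi(\zeta)=\T(b(\zeta))\,h^{-\zeta/2}q_N.
$$
These functions take values in $q_NMq_N$. The function
$\Phi(\zeta)=\tau(\varphi(\zeta)Vx(\zeta))$ is bounded and continuous on the
strip, and holomorphic inside. Since $r=2p$, at $\zeta=2-p=2\beta$ we have
$x(\zeta)=x$ and $\varphi(\zeta)=\T\varphi$.

If $\re\zeta=0$, then $\norm{x(\zeta)}_p\leq2$ and
$\norm{\varphi(\zeta)}_{p'}\lesssim1$. So
$\vert\Phi(\zeta)\vert\lesssim\norm{V}$.

If $\zeta=1+it$, then $\xi(\zeta)$ and $\eta(\zeta)$ lie in the unit ball of
$L^r$, and $b(\zeta)$ lies in the unit ball of $L^{r'}$. Thus
$\norm{\varphi(\zeta)h^{1/2}}_{r'}\lesssim1$. Moreover
$$
h^{1/2}\varphi(\zeta)=\sum_{n\geq0}2^{-n/2}
\Bigl(\sum_je_{j-n}b(\zeta)e_j\Bigr)h^{-it/2}.
$$
Each map $y\mapsto\sum_je_{j-n}ye_j$ is an average of isometries of $L^{r'}$.
Hence $\norm{h^{1/2}\varphi(\zeta)}_{r'}\lesssim1$, and (\ref{3End}) gives
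$\vert\Phi(\zeta)\vert\lesssim K$.

By the three lines lemma, $\vert\Phi(2-p)\vert\lesssim\norm{V}^{p-1}K^{2-p}$.
\end{proof}

\section{Preparatory results}\label{SPrep}
Let $(T_t)_{t\geq0}$ be a $C_0$-semigroup of positive contractions on $L^p$,
with generator $-A$, and let $B=A^{1/2}$. For $t>0$ we set
$$
E_t=(I+t^2A)^{-1}=t^{-2}\int_0^\infty e^{-s/t^2}T_s\,ds,\qquad
R_t=(I+tB)^{-1}.
$$
Kato's formula \cite{K1} reads
\begin{equation}\label{4Sub}
R_t=\frac2\pi\int_0^\infty\frac{t}{s^2+t^2}\,E_s\,ds.
\end{equation}
Thus $E_t$ and $R_t$ are positive contractions. Also $R_t\to I$ strongly as
$t\to0$. We work with $R_t$ rather than $E_t$ because it satisfies a two-sided
Harnack inequality.

\begin{lemma}\label{4Harnack}
For all $t,t'>0$, we have
$$
R_t\leq\max\Bigl(\frac t{t'},\frac{t'}t\Bigr)R_{t'},\qquad
R_t^2\leq8R_t,\qquad E_tR_t\leq160R_t.
$$
\end{lemma}

\begin{proof}
The first inequality follows by comparing the kernels in (\ref{4Sub}). The
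resolvent identity gives
\begin{equation}\label{4Res}
R_{2t}=\tfrac12(I+R_{2t})R_t.
\end{equation}
Hence $R_t^2\leq2R_{2t}R_t\leq4R_{2t}\leq8R_t$. The resolvent identity also
gives $E_s\geq(t/s)^2E_t$ for $s\geq t$. Restricting (\ref{4Sub}) to
$t\leq s\leq2t$, we obtain $E_t\leq20R_t$, and the last inequality follows.
\end{proof}

For $z\in L^p$ and $k\in\Zdb$ we use the notation
$$
z_k=R_{2^k}z.
$$
By (\ref{4Res}), the sequence $(\norm{z_k}_p)_k$ is non-increasing. It tends to
$\norm{z}_p$ as $k\to-\infty$.

\begin{proposition}\label{4Square}
For every $f\in L^p_+$,
$$
\sum_{k\in\Zdb}\norm{f_k-f_{k+1}}_{f_k}^2\lesssim\norm{f}_p^p.
$$
\end{proposition}

\begin{proof}
Apply Lemma \ref{3Lower} with $h=f_{k+1}$ and $x=f_k-f_{k+1}$. Here $h+x=f_k$
and, by (\ref{4Res}), $h-x=R_{2^{k+1}}f_k$. Both elements are positive, with
norm at most $\norm{f_k}_p$. Therefore
$$
\norm{f_k-f_{k+1}}_{f_{k+1}}^2\lesssim\norm{f_k}_p^p-\norm{f_{k+1}}_p^p.
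$$
Since $f_{k+1}\leq2f_k$, we may replace the weight $f_{k+1}$ by $f_k$, by
(\ref{3Mono}). Now sum over $k$.
\end{proof}

The next inequality goes in the opposite direction, and it holds for all
elements of $L^p$.

\begin{proposition}\label{4Reverse}
For every $z\in L^p$,
$$
\norm{z}_p^p\leq\lim_{k\to\infty}\norm{z_k}_p^p
+4\sum_{k\in\Zdb}\Delta_{z_k}\bigl(2(z_{k+3}-z_k)\bigr).
$$
\end{proposition}

\begin{proof}
Let $a_k=\norm{z_k}_p^p$. Fix $k$ and set $t=2^k$, $w=z_{k+3}-z_k$ and
$y=z_k+2w$. Write $\ell$ and $\Delta$ for $\ell_{z_k}$ and $\Delta_{z_k}$. The
operator $S=\frac12(I+R_{2t})$ is a contraction. Hence, by convexity,
$$
a_k+\ell(Sy-z_k)\leq\norm{Sy}_p^p\leq\norm{y}_p^p=a_k+\ell(2w)+\Delta(2w).
$$
This means that
\begin{equation}\label{4Key}
\ell(Sy-y)\leq\Delta(2w).
\end{equation}
Since $I-S=tBR_{2t}$, we have
$$
(I-S)z_k=z_k-z_{k+1},\qquad(I-S)z_{k+3}=\tfrac16(z_{k+1}-z_{k+3}).
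$$
As $y=2z_{k+3}-z_k$, it follows that $3(Sy-y)=4(z_k-z_{k+1})+w$. Now
$\ell(z_k-z_{k+1})\geq a_k-a_{k+1}$ by convexity, and
$\ell(w)=a_{k+3}-a_k-\Delta(w)$. So (\ref{4Key}) yields
$$
4(a_k-a_{k+1})-(a_k-a_{k+3})\leq3\Delta(2w)+\Delta(w)\leq4\Delta(2w).
$$
The sum of the left-hand side over $k\in\Zdb$ is equal to
$\norm{z}_p^p-\lim_{k\to\infty}a_k$.
\end{proof}

\section{Proof of Theorem \ref{1Main}}\label{SProof}
We prove a slightly more general statement, which will be needed in Section
\ref{SDom}. Let $\rho$ be a trace preserving $*$-automorphism of $M$ with
$\rho^2=I$. Let $\Pi$ be one of the two contractive projections
$\frac12(I\pm\rho)$ on $L^p$.

\begin{theorem}\label{5General}
Let $1<p<\infty$. Let $(T_t)_{t\geq0}$ be a $C_0$-semigroup of positive
contractions on $L^p$ that commutes with $\rho$, and let $-A$ be its generator.
Let $A_X$ be the part of $A$ in $X=\Pi(L^p)$, and assume that
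$\Lambda=\Lambda(A_X)$ is finite. Then $A_X$ has a bounded
$H^\infty(\Sigma_\theta)$ calculus for $\theta=\pi/2-c_p/\Lambda$, with a bound
depending only on $p$ and $\Lambda$.
\end{theorem}

Theorem \ref{1Main} is the case $\rho=\Pi=I$, combined with Theorem
\ref{2Known}, (1).

The hypotheses pass to the adjoint semigroup on $L^{p'}$, so we may assume that
$p\leq2$. We write the proof for $p<2$. It applies equally to $p=2$ if every
norm $\norm{\,\cdotp}_h$ is replaced by $\norm{\,\cdotp}_2$, since the estimates
of Section \ref{SWeights} are then trivial. We may assume that $X\neq\{0\}$, so
that $\Lambda\geq1$.

Fix $f\in L^p_+$. We set
$$
x=\Pi f,\qquad\sigma=f+\rho f,\qquad h_t=R_t\sigma.
$$
Then $\rho h_t=h_t$. By Lemma \ref{4Harnack}, the spaces $H_{h_t}$ coincide as
sets. We let $H$ be their intersection with $X$, and we write
$\norm{\,\cdotp}_{(t)}$ for $\norm{\,\cdotp}_{h_t}$. By (\ref{3Mono}),
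\begin{equation}\label{5Compare}
\norm{y}_{(t)}\leq\max(t/t',t'/t)^\beta\,\norm{y}_{(t')}.
\end{equation}
Since $R_th_t\leq8h_t$, Proposition \ref{3Gain} shows that
\begin{equation}\label{5Rt}
\norm{R_ty}_{(t)}\lesssim\norm{y}_{(t)},\qquad y\in H.
\end{equation}

\subsection{Weighted estimates for the resolvent}

\begin{lemma}\label{5Resolvent}
There is $c\in(0,1/4]$, depending only on $p$, with the following property. Let
$\delta=c/\Lambda$ and $\omega=\pi/2-\arctan(\delta/2)$. Then $A_X$ is sectorial
of angle less than $\omega$. Moreover, if $\arg\mu=\pm\omega$ and
$1\leq t^2\vert\mu\vert\leq4$, then $(\mu-A_X)^{-1}$ preserves $H$ and
$$
\norm{\mu(\mu-A_X)^{-1}y}_{(t)}\lesssim_\Lambda\norm{y}_{(t)},\qquad y\in H.
$$
\end{lemma}

\begin{proof}
Let $b\in\Rdb\setminus\{0\}$, and set $\kappa=\delta\vert b\vert$ and
$t_0=\kappa^{-1/2}$. Consider
$$
V=\kappa(\kappa-ib+A)^{-1}\Pi=\int_0^\infty\kappa e^{-\kappa s}e^{ibs}\,T_s\Pi\,ds.
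$$
On the one hand, $\norm{V}\leq\kappa\Lambda/\vert b\vert=c$. On the other hand,
split $\cos(bs)$ and $\sin(bs)$ into positive and negative parts, and use
$\Pi=\frac12(I\pm\rho)$. This writes $V$ as a combination, with coefficients of
modulus $\frac12$, of eight positive contractions of the form $W$ or $W\rho$,
where $0\leq W\leq E_{t_0}$. By Lemma \ref{4Harnack}, each of them maps
$h_{t_0}$ to an element dominated by $160h_{t_0}$. Proposition \ref{3Gain}
therefore gives
$$
\norm{Vy}_{(t_0)}\lesssim c^{p-1}\norm{y}_{(t_0)},\qquad y\in H.
$$
We fix $c$ so small that $V$ has norm at most $1/4$ both on $X$ and on
$(H,\norm{\,\cdotp}_{(t_0)})$.

Let $\mu=a+ib$ with $0\leq a\leq\kappa$. Then $A_X-\mu$ is invertible, and
$$
(A_X-\mu)^{-1}=\frac1\kappa\sum_{n\geq0}\Bigl(\frac{\kappa+a}\kappa\Bigr)^nV^{n+1}
\quad\hbox{on }X.
$$
This operator has norm at most $1/(2\kappa)$ on each of the two spaces. The
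estimate on $X$ shows that $A_X$ is sectorial of angle at most
$\pi/2-\arctan\delta$. The rays $\arg\mu=\pm\omega$ correspond to $a=\kappa/2$.
On these rays, $\vert\mu\vert/\kappa$, $t/t_0$ and $t_0/t$ are bounded in terms
of $\delta$. The last assertion now follows from (\ref{5Compare}).
\end{proof}

We take $\theta=\pi/2-\delta/4$, which is larger than $\omega$. For $j\in\Zdb$,
let
$$
d_j=x_j-x_{j+1}=2^jB\,R_{2^j}R_{2^{j+1}}x.
$$
The positive elements $f$, $\rho f$ and $\sigma$ are all dominated by $\sigma$.
Applying Proposition \ref{4Square} to each of them and using (\ref{3Mono}), we
find that $d_j\in H$ and that
\begin{equation}\label{5Square}
\sum_{j\in\Zdb}\Bigl(\norm{d_j}_{(2^j)}^2+
\norm{\sigma_j-\sigma_{j+1}}_{(2^j)}^2\Bigr)\lesssim\norm{f}_p^p.
\end{equation}

\begin{lemma}\label{5Blocks}
Let $m\in H_0^\infty(\Sigma_\theta)$ with $\norm{m}_\infty\leq1$, and let
$g=m(A_X)x$. Then
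$$
\sum_{k\in\Zdb}\norm{g_{k+3}-g_k}_{(2^k)}^2\lesssim_\Lambda\norm{f}_p^p.
$$
\end{lemma}

\begin{proof}
In this proof all operators are restricted to $X$. We have
$g_{k+3}-g_k=F_k(B)x$, where
$$
F_k(\lambda)=\Bigl(\frac1{1+2^{k+3}\lambda}-\frac1{1+2^k\lambda}\Bigr)m(\lambda^2).
$$
On $\Sigma_{\theta/2}$, this function satisfies
$\vert F_k(\lambda)\vert\lesssim
\min\bigl(2^k\vert\lambda\vert,(2^k\vert\lambda\vert)^{-1}\bigr)$. Let $\Gamma$
be the boundary of $\Sigma_{\omega/2}$, positively oriented. By Cauchy's theorem,
$\int_\Gamma F_k(\lambda)(\lambda+B)^{-1}d\lambda=0$. Since
$(\lambda-B)^{-1}-(\lambda+B)^{-1}=2B(\lambda^2-A)^{-1}$, we obtain
\begin{equation}\label{5Cauchy}
g_{k+3}-g_k=\frac1{\pi i}\int_\Gamma F_k(\lambda)\,B(\lambda^2-A)^{-1}x\,d\lambda.
\end{equation}

Let $\lambda\in\Gamma$ with $2^{-j}\leq\vert\lambda\vert<2^{1-j}$, and put
$t=2^j$. By the definition of $d_j$,
$$
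B(\lambda^2-A)^{-1}x=t^{-1}(I+3tB+2t^2A)(\lambda^2-A)^{-1}d_j.
$$
Lemma \ref{5Resolvent} shows that $(\lambda^2-A)^{-1}$ and
$t^2A(\lambda^2-A)^{-1}$ have norm $\lesssim_\Lambda t^2$ on
$(H,\norm{\,\cdotp}_{(t)})$. The same is true for $tB(\lambda^2-A)^{-1}$, by
(\ref{5Rt}) and the identity $tB=I-R_t(I-t^2A)$ on the domain of $A$. Hence
$$
\norm{\lambda B(\lambda^2-A)^{-1}x}_{(2^j)}\lesssim_\Lambda\norm{d_j}_{(2^j)}.
$$
We insert this in (\ref{5Cauchy}) and change the weight by (\ref{5Compare}).
This gives
$$
\norm{g_{k+3}-g_k}_{(2^k)}\lesssim_\Lambda
\sum_{j\in\Zdb}2^{-(1-\beta)\vert j-k\vert}\,\norm{d_j}_{(2^j)}.
$$
The result follows from Young's convolution inequality and (\ref{5Square}).
\end{proof}

\subsection{End of the proof}
Let $m$ and $g$ be as in Lemma \ref{5Blocks}. Assume first that
$m(\overline\lambda)=\overline{m(\lambda)}$. The semigroup preserves adjoints
and $x$ is self-adjoint, so $g$ is self-adjoint. Consider
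$$
z=\sigma+ig.
$$
Then $z_k=\sigma_k+ig_k$, where $\sigma_k=h_{2^k}$ is positive and $g_k$ is
self-adjoint. Lemma \ref{3Upper} thus gives
$$
\Delta_{z_k}\bigl(2(z_{k+3}-z_k)\bigr)\lesssim
\norm{\sigma_{k+3}-\sigma_k}_{(2^k)}^2+\norm{g_{k+3}-g_k}_{(2^k)}^2.
$$
By (\ref{5Compare}), (\ref{5Square}) and Lemma \ref{5Blocks}, the sum of the
right-hand side over $k$ is $\lesssim_\Lambda\norm{f}_p^p$.

As $k\to\infty$, we have $g_k\to0$. Indeed
$g_k=(I+2^kB)^{-1}m(A_X)x$, and dominated convergence applies to the Cauchy
integral of $(1+2^k\lambda)^{-1}m(\lambda^2)$. Hence
$\lim_k\norm{z_k}_p\leq\norm{\sigma}_p\leq2\norm{f}_p$. Proposition
\ref{4Reverse} now yields
$$
\norm{m(A_X)\Pi f}_p=\norm{g}_p\leq\norm{z}_p\lesssim_\Lambda\norm{f}_p.
$$

An arbitrary $m$ can be written as $m_1+im_2$, where
$m_j(\overline\lambda)=\overline{m_j(\lambda)}$ and
$\norm{m_j}_\infty\leq\norm{m}_\infty$. An arbitrary element of $L^p$ is a
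combination, with unimodular coefficients, of four positive elements of no
larger norm. We conclude that $\norm{m(A_X)}\lesssim_\Lambda\norm{m}_\infty$ for
all $m\in H_0^\infty(\Sigma_\theta)$. This proves Theorem \ref{5General}, with
$c_p=c/4$. \qed

\section{Ritt operators}\label{SRitt}

\subsection{Proof of Theorem \ref{1Ritt}}
The polynomials $z^n$ and $nz^{n-1}(z-1)$ are uniformly bounded on a Stolz
domain. Hence (ii) implies (i).

Assume (i). We apply Theorem \ref{1Main} to the semigroup $e^{-t(I-T)}$, and then
Theorem \ref{2Known}, (2). This shows that $T$ satisfies (ii) and is $R$-Ritt.
The same applies to $T^*$ on $L^{p'}$.

We construct the dilation as in \cite{AL,AFL}. Let $P$ be the mean ergodic
projection of $T$. Since $T$ is a Ritt operator, $T^n\to P$ strongly. By Theorem
\ref{2Known}, (2), the formula
\begin{equation}\label{6J}
Jx=1\otimes Px+\sum_{k\geq0}\varepsilon_k\otimes T^k(I-T)^{1/2}x
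\end{equation}
defines a bounded operator $J\colon L^p\to L^p(\Omega_0;L^p)$. Let
$J'\colon L^{p'}\to L^{p'}(\Omega_0;L^{p'})$ be the operator associated with
$T^*$ in the same way. By the orthogonality of the $\varepsilon_k$,
$$
J'^*U^nJ=P+\sum_{k\geq0}T^{n+2k}(I-T),
$$
where the series converges in the weak operator topology. Set
$Q=(I+T-P)J'^*$. Then
$$
QU^nJ=P+T^n\sum_{k\geq0}T^{2k}(I-T^2)=P+T^n(I-P)=T^n.
$$
This proves (\ref{1Dil}). \qed

\subsection{Complementary results}
The next statement contains the continuous and the multivariable versions of
the dilation theorem. The argument for (2) is that of \cite{ArL}.

\begin{corollary}\label{6Commuting}
Let $1<p<\infty$.
\begin{itemize}
\item [(1)] Let $(T_t)_{t\geq0}$ be a bounded analytic semigroup of positive
contractions on $L^p(M)$. Then $T_t=QU_tJ$ for $t\geq0$, where $(U_t)$ is a
$C_0$-group of isometries of some space $L^p(\Omega;L^p(M))$ and $J,Q$ are
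bounded.
\item [(2)] Let $T_1,\ldots,T_d$ be commuting positive Ritt contractions on
$L^p(M)$. Let $U_1,\ldots,U_d$ be the shifts of the $d$ factors of $\Omega_0^d$,
acting on $L^p(\Omega_0^d;L^p(M))$. Then there are bounded operators $J,Q$ such
that
$$
T_1^{n_1}\cdots T_d^{n_d}=QU_1^{n_1}\cdots U_d^{n_d}J,\qquad n_1,\ldots,n_d\geq0.
$$
\end{itemize}
\end{corollary}

\begin{proof}
Part (1) follows from Theorems \ref{1Main} and \ref{2Known}. For (2), let
$J_1,Q_1$ be the operators constructed above for $T_1$. If $S$ commutes with
$T_1$, then (\ref{6J}) shows that $J_1S=(I\otimes S)J_1$. Hence
$T_1^{n_1}S=Q_1U_1^{n_1}(I\otimes S)J_1$. Take $S=T_2^{n_2}\cdots T_d^{n_d}$ and
argue by induction on $d$.
\end{proof}

We turn to maximal inequalities, and we refer to \cite{JX} for the space
$L^p(M;\ell^\infty)$. The theorem of \cite{Erg} states that for $1<p<\infty$ and
any positive contraction $T$ on $L^p(M)$,
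\begin{equation}\label{6Erg}
\Bigl\Vert\Bigl(\frac1n\sum_{k=0}^{n-1}T^kx\Bigr)_{n\geq1}
\Bigr\Vert_{L^p(M;\ell^\infty)}\leq C\norm{x}_p.
\end{equation}
This is the only place where we use it. For Ritt operators, the averages can be
replaced by the powers. Such a result was proved in \cite{JX,Bek,LMX} for
operators that are contractive on both $L^1(M)$ and $M$.

\begin{corollary}\label{6Max}
Let $1<p<\infty$ and let $T$ be a positive Ritt contraction on $L^p(M)$. Then
there is a constant $C$ such that
$$
\bigl\Vert(T^nx)_{n\geq1}\bigr\Vert_{L^p(M;\ell^\infty)}\leq C\norm{x}_p,
\qquad x\in L^p(M).
$$
\end{corollary}

\begin{proof}
Let $A=I-T$ and $F(\lambda)=e^{-\lambda}-(1+\lambda)^{-1}$. We write
$$
T^n=(I+nA)^{-1}+F(nA)+(T^n-e^{-nA}).
$$
The operator $(I+nA)^{-1}=(n+1)^{-1}\sum_{k\geq0}(n/(n+1))^kT^k$ is a convex
combination of ergodic averages. So the first term is controlled by
(\ref{6Erg}).

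For the second term we use Cowling's method \cite{Cow}. We have
$F(\lambda)=\int_{\Rdb}\widehat F(s)\lambda^{is}ds$, where
$\widehat F(s)=O(e^{-\nu\vert s\vert})$ for every $\nu<\pi/2$. The operator
$F(nA)$ vanishes on $\ker A$. On the closure of the range of $A$, Theorem
\ref{1Main} gives $\norm{A^{is}}\leq Ce^{\theta\vert s\vert}$ with
$\theta<\pi/2$. For $x$ in that subspace,
$F(nA)x=\int_{\Rdb}\widehat F(s)n^{is}A^{is}x\,ds$. Since
$\norm{(n^{is}y)_n}_{L^p(M;\ell^\infty)}\leq\norm{y}_p$, the required bound
follows by integration.

Finally, on a Stolz domain both $\vert z\vert$ and $\vert e^{z-1}\vert$ are at
most $e^{-c\vert1-z\vert}$ for some $c>0$. Hence
$$
\vert z^n-e^{n(z-1)}\vert\leq Cn\vert1-z\vert^2e^{-c(n-1)\vert1-z\vert}\leq C'/n.
$$
By Theorem \ref{1Ritt}, $\norm{T^n-e^{-nA}}=O(1/n)$. The third term is therefore
bounded into $\ell^p(L^p(M))$, which embeds contractively in
$L^p(M;\ell^\infty)$.
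\end{proof}

\begin{remark}\label{6HM}
The operators $J$ and $Q$ of Theorem \ref{1Ritt} cannot in general be taken to be
a $*$-homomorphism and its conditional expectation. By \cite{HM,DL}, a Schur
multiplier on $M_4$ is absolutely dilatable if and only if its symbol is
$[\tau(d_i^*d_j)]$ for unitaries $d_i$ of a von Neumann algebra with a tracial
state, and some positive unital multiplier is not of this form. The set of such
symbols is closed, by an ultraproduct argument. So if we multiply the
off-diagonal entries of that multiplier by $1-\varepsilon$, with $\varepsilon>0$
small, it still has no absolute dilation. It is now diagonalizable, with
eigenvalues equal to $1$ or of modulus less than $1$. Hence it is a positive Ritt
contraction on $L^p(M_4)$.
\end{remark}

\section{The dominated case}\label{SDom}
In the commutative setting, the results of \cite{LMX} hold for contractively
regular operators, which need not be positive. We give a non-commutative
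extension of the same kind. For an operator $T$ on $L^p(M)$, let
$T^\circ x=(Tx^*)^*$. We say that $T$ is \emph{dominated} if there are operators
$S_1,S_2$ on $L^p(M)$ such that
$$
\mathbf T\colon
\begin{pmatrix}x_{11}&x_{12}\\x_{21}&x_{22}\end{pmatrix}\longmapsto
\begin{pmatrix}S_1x_{11}&Tx_{12}\\T^\circ x_{21}&S_2x_{22}\end{pmatrix}
$$
is a positive contraction on $L^p(M_2(M))$. No analyticity is required of $S_1$
or $S_2$.

\begin{theorem}\label{7Dom}
Let $1<p<\infty$ and let $T$ be a dominated operator on $L^p(M)$ such that
$\Lambda(I-T)<\infty$. Then $I-T$ has a bounded $H^\infty(\Sigma_\theta)$
calculus for some $\theta<\pi/2$. In particular, all the conclusions of Theorem
\ref{1Ritt} hold for dominated Ritt operators.
\end{theorem}

\begin{proof}
Let $\rho$ be the conjugation by $\operatorname{diag}(1,-1)$ on $M_2(M)$, and let
$\Pi=\frac12(I-\rho)$. The semigroup $e^{-t(I-\mathbf T)}$ consists of positive
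contractions and commutes with $\rho$. The range of $\Pi$ is the space of
off-diagonal matrices, which is isometric to $L^p(M)\oplus_pL^p(M)$. On this
space $\mathbf T$ acts as $T\oplus T^\circ$, and
$\Lambda(I-T^\circ)=\Lambda(I-T)$. So Theorem \ref{5General} applies and gives
the first assertion. The proof of Theorem \ref{1Ritt} uses positivity only to
obtain this calculus, so the second assertion follows.
\end{proof}

\begin{remark}\label{7Polygon}
Theorem \ref{7Dom} also applies to operators with several peripheral spectral
values. Suppose that $I_{M_2}\otimes T$ is a positive contraction on
$L^p(M_2(M))$. Let $E$ be a finite subset of the unit circle, and suppose that
$$
\norm{(z-T)^{-1}}\leq C\max_{\xi\in E}\vert z-\xi\vert^{-1},\qquad\vert z\vert>1.
$$
These are the Ritt$_E$ operators of \cite{BL}. For $\xi\in E$, the operator
$\overline\xi T$ is dominated, as one sees by composing $I_{M_2}\otimes T$ with
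the conjugation by $\operatorname{diag}(\overline\xi,1)$. Taking
$z=\xi(1+\lambda)$ above shows that $\Lambda(I-\overline\xi T)<\infty$. Hence
each $I-\overline\xi T$ has a bounded $H^\infty$ calculus of angle less than
$\pi/2$. By \cite{BL}, it follows that $T$ has a bounded polygonal functional
calculus. In particular, $T$ is polynomially bounded.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Erg} \emph{Akcoglu's maximal ergodic theorem on non-commutative
$L_p$-spaces}, preprint, arXiv:2612.15450 (2026).

\bibitem{AS} M. A. Akcoglu and L. Sucheston, \emph{Dilations of positive
contractions on $L_p$ spaces}, Canad. Math. Bull. 20 (1977), 285--292.

\bibitem{AFL} C. Arhancet, S. Fackler and C. Le Merdy, \emph{Isometric dilations
and $H^\infty$ calculus for bounded analytic semigroups and Ritt operators},
Trans. Amer. Math. Soc. 369 (2017), 6899--6933.

\bibitem{AL} C. Arhancet and C. Le Merdy, \emph{Dilation of Ritt operators on
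$L^p$-spaces}, Israel J. Math. 201 (2014), 373--414.

\bibitem{ArL} O. Arrigoni and C. Le Merdy, \emph{$H^\infty$-functional calculus
for commuting families of Ritt operators and sectorial operators}, Oper.
Matrices 13 (2019).

\bibitem{Bek} T. N. Bekjan, \emph{Noncommutative maximal ergodic theorems for
positive contractions}, J. Funct. Anal. 254 (2008).

\bibitem{BL} O. Bouabdillah and C. Le Merdy, \emph{Polygonal functional calculus
for operators with finite peripheral spectrum}, Israel J. Math. 263 (2024).

\bibitem{Choi} M.-D. Choi, \emph{Some assorted inequalities for positive linear
maps on $C^*$-algebras}, J. Operator Theory 4 (1980), 271--285.

\bibitem{CLR} C. Coine, M. Laforge and \'E. Ricard, \emph{Schur tests and
estimates for positive semigroups on non commutative $L_p$}, preprint,
arXiv:2609.09339 (2026).

\bibitem{Cow} M. Cowling, \emph{Harmonic analysis on semigroups}, Ann. of Math.
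117 (1983), 267--283.

\bibitem{DL} C. Duquet and C. Le Merdy, \emph{A characterization of absolutely
dilatable Schur multipliers}, arXiv preprint (2023).

\bibitem{FW} A. M. Fr\"ohlich and L. Weis, \emph{$H^\infty$ calculus and
dilations}, Bull. Soc. Math. France 134 (2006), 487--508.

\bibitem{HM} U. Haagerup and M. Musat, \emph{Factorization and dilation problems
for completely positive maps on von Neumann algebras}, Comm. Math. Phys. 303
(2011), 555--594.

\bibitem{Haa} M. Haase, \emph{The functional calculus for sectorial operators},
Birkh\"auser, 2006.

\bibitem{HRW} G. Hong, S. K. Ray and S. Wang, \emph{Maximal ergodic inequalities
for some positive operators on noncommutative $L_p$-spaces}, J. London Math.
Soc. 108 (2023).

\bibitem{HN} T. Hyt\"onen and A. Naor, \emph{Heat flow and quantitative
differentiation}, J. Eur. Math. Soc. 21 (2019).

\bibitem{JL} M. Junge and C. Le Merdy, \emph{Dilations and rigid factorisations
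on noncommutative $L^p$-spaces}, J. Funct. Anal. 249 (2007), 220--252.

\bibitem{JLX} M. Junge, C. Le Merdy and Q. Xu, \emph{$H^\infty$ functional
calculus and square functions on noncommutative $L^p$-spaces}, Ast\'erisque 305
(2006).

\bibitem{JP} M. Junge and J. Parcet, \emph{Rosenthal's theorem for subspaces of
noncommutative $L_p$}, Duke Math. J. 141 (2008), 75--122.

\bibitem{JRS} M. Junge, \'E. Ricard and D. Shlyakhtenko, \emph{Noncommutative
diffusion semigroups and free probability}, manuscript.

\bibitem{JX} M. Junge and Q. Xu, \emph{Noncommutative maximal ergodic theorems},
J. Amer. Math. Soc. 20 (2007), 385--439.

\bibitem{KW} N. J. Kalton and L. Weis, \emph{The $H^\infty$-calculus and sums of
closed operators}, Math. Ann. 321 (2001), 319--345.

\bibitem{K1} T. Kato, \emph{Note on fractional powers of linear operators},
Proc. Japan Acad. 36 (1960), 94--96.

\bibitem{K2} T. Kato, \emph{Fractional powers of dissipative operators}, J.
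Math. Soc. Japan 13 (1961), 246--274.

\bibitem{LM} C. Le Merdy, \emph{$H^\infty$ functional calculus and square
function estimates for Ritt operators}, Rev. Mat. Iberoam. 30 (2014),
1149--1190.

\bibitem{LMX} C. Le Merdy and Q. Xu, \emph{Maximal theorems and square functions
for analytic operators on $L^p$-spaces}, J. London Math. Soc. 86 (2012),
343--365.

\bibitem{PR} S. Palai and S. K. Ray, \emph{Maximal ergodic theorems for
operators with finite peripheral spectrum}, preprint, arXiv:2606.16506 (2026).

\bibitem{PX} G. Pisier and Q. Xu, \emph{Non-commutative $L^p$-spaces}, in:
Handbook of the geometry of Banach spaces, Vol. 2, North-Holland, 2003,
1459--1517.

\bibitem{RX} \'E. Ricard and Q. Xu, \emph{Complex interpolation of weighted
noncommutative $L_p$-spaces}, Houston J. Math. 37 (2011).

\bibitem{St} E. M. Stein, \emph{Topics in harmonic analysis related to the
Littlewood--Paley theory}, Princeton University Press, 1970.

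\bibitem{W1} L. Weis, \emph{A new approach to maximal $L_p$-regularity}, in:
Evolution equations and their applications in physical and life sciences,
Dekker, 2001, 195--214.

\bibitem{W2} L. Weis, \emph{Operator-valued Fourier multiplier theorems and
maximal $L_p$-regularity}, Math. Ann. 319 (2001), 735--758.

\end{thebibliography}

\end{document}
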